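\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\bZ{\mathbb{Z}}
\newcommand\bN{\mathbb{N}}
\newcommand\bR{\mathbb{R}}
\newcommand\bC{\mathbb{C}}
\newcommand\SL{\operatorname{SL}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{maincon}{Main Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Non-freeness by counting]{A counting proof of non-freeness for groups generated by two rational parabolic elements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Parabolic elements, free groups, relation numbers, M\"obius groups}
\subjclass[2020]{Primary: 20E05, 20H10; Secondary: 30F35, 11D68}

\begin{abstract}
Consider the group $G_q$ with generators
\[
a=\begin{pmatrix}1&0\\1&1\end{pmatrix},\quad
b_q=\begin{pmatrix}1&q\\0&1\end{pmatrix}.
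\]
Kim and Koberda proved, with the help of a computer, that $G_{s/r}$ is not free when $0<s/r<4$, $1\le s\le 27$ and $s\ne24$. They found relations of a specific short form for all but finitely many $r$ when $s\ne 24$, and for a density-one set of $r$ when $s=24$. We give a short proof of their theorem that uses no computer. It proves more: short relations exist for all but finitely many $r$ also when $s=24$, they exist for a density-one set of $r$ for every $s$, and $G_q$ is non-free for every nonzero rational $q\in(-4,4)$. The last statement answers a question of Lyndon and Ullman.
\end{abstract}

\maketitle

\section{Introduction}

Given $q\in\bC$, put
\[
a=\begin{pmatrix}1&0\\1&1\end{pmatrix},\quad
b_q=\begin{pmatrix}1&q\\0&1\end{pmatrix},\quad
G_q=\langle a,b_q\rangle\le\SL_2(\bC).
\]
For real $q$ with $|q|\ge4$, this group is free by theorems of Sanov~\cite{Sanov} and Brenner~\cite{Brenner}. Lyndon and Ullman~\cite{LU} asked about the remaining rational parameters, and Kim and Koberda~\cite{KK} formulated the expected answer.

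\begin{maincon}
No rational $q$ with $0<|q|<4$ gives a free group $G_q$.
\end{maincon}

\subsection{Main results}
We use the terminology of~\cite{KK}.

\begin{defn}
A number $q$ is a \emph{relation number} if $G_q$ fails to be free of rank two. It is a \emph{$2$--step relation number} if some alternating product
\[
b_q^{m_1}a^{m_2}\cdots b_q^{m_{2k+1}},\qquad 0\le k\le2,\quad m_i\in\bZ\setminus\{0\},
\]
is lower triangular.
\end{defn}

Our aim is a simple proof of the following result.

\begin{thm}[{Kim--Koberda~\cite[Theorem 1.4]{KK}}]\label{t:KK}
Let $1\le s\le27$ be an integer.
\begin{enumerate}
\item If $s\ne24$, then $s/r$ is a $2$--step relation number for all but finitely many nonzero integers $r$, and it is a relation number whenever $|s/r|<4$.
\item If $s=24$, then the $r\in\bN$ for which $s/r$ is a $2$--step relation number have natural density one.
\end{enumerate}
\end{thm}

We treat the assertions about $2$--step relation numbers separately from the assertion about relation numbers. Theorem~\ref{t:KK} is contained in the next two theorems, whose proofs are independent of each other.

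\begin{thm}\label{t:two}
Let $s$ be a positive integer.
\begin{enumerate}
\item If $s\le27$, then $s/r$ is a $2$--step relation number for all but finitely many nonzero integers $r$.
\item For every $s$, the $r\in\bN$ for which $s/r$ is a $2$--step relation number have natural density one.
\end{enumerate}
\end{thm}

\begin{thm}\label{t:all}
Every rational number in $(-4,4)$ is a relation number.
\end{thm}

Since $G_q$ is not cyclic for $q\ne0$, Theorem~\ref{t:all} is the Main Conjecture. Theorem~\ref{t:two}(2) implies the density bound of~\cite[Theorem 1.5]{KK} and answers~\cite[Question 1.6]{KK}.

\subsection{Notes and references}
Farbman~\cite{Farbman} proved the Main Conjecture for numerators up to $16$. The closest work to ours is~\cite{KK}. The proof of Theorem~\ref{t:KK} given there uses a computer search for coverings of $\bZ$ by suitable residue classes, two orbit algorithms run for up to $5000$ iterations on the exceptional fractions, and, for $s=24$, an induction over the moduli $24\cdot1680\cdot3^i$ with a computer-verified base case.

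Further families of rational relation numbers are constructed in~\cite{Smilga,BTWZZ,JY}; the introduction of~\cite{JY} surveys the problem. Relations necessarily become long as $q$ approaches $4$; see~\cite{Yaari}. Brody, Fisher, Mj and van Limbeek~\cite{BFMvL} deduced the Main Conjecture from the Greenberg--Shalom hypothesis. Under that hypothesis they show that $G_{s/r}$ has finite index in $\SL_2(\bZ[1/r])$ for reduced non-integral $s/r\in(-4,4)$; see also~\cite{NB}. We do not prove this stronger statement.

Several of our ingredients are known. The use of triangular words goes back to~\cite{LU}. Lemma~\ref{l:adm} is essentially~\cite[Lemma 3.2]{KK}, and the idea of applying it along a covering by residue classes is also from~\cite{KK}. Divisor arguments like those of Section~\ref{s:families} are familiar from work on sums of three unit fractions~\cite{SW,ET}. Lemma~\ref{l:growth} is a form of Beardon's theorem~\cite{Beardon} that a non-elementary Fuchsian group with a parabolic element has critical exponent greater than $1/2$. Our use of that threshold was suggested by the principle that two Cantor sets in the line tend to intersect when their dimensions add up to more than one~\cite{MY}. All the lemmas are proved below, and none of these works is needed to read the proofs.

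\subsection{General strategy and intuition}
Both theorems rest on the pigeonhole principle.

A number $q$ is a $2$--step relation number as soon as two of the numbers $m/(1+qmn)$ agree modulo $\bZ$. For $q=s/r$, every divisor of a certain integer of size about $r/s$ gives such a number, with a common denominator at most $s$. Almost all integers have more than $s$ divisors, and this proves the density statement. For $s\le27$, a closer look at divisors handles all large $r$, with a short table needed in four cases.

For Theorem~\ref{t:all}, suppose that $G_q$ is free, and count its elements of bounded norm according to their denominators. The powers of an elliptic element provide an initial supply. We form products of the elements in hand, and multiply them by integer matrices in $G_q$ of norm at most $R$, which does not affect denominators. There are at least about $R^\sigma$ such matrices, with $\sigma>1$. Among the pairs $(g,g')$ of resulting elements, a proportion at least about $R^{-2}$ have $g^{-1}g'$ bounded. We therefore gain a factor $R^{2\sigma-2}$, while freeness limits the repetitions among the elements $g^{-1}g'$. After enough rounds, we have more bounded elements with a given denominator than there are matrices of that kind.

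\section{Notation and terminology}

Divisors may be positive or negative, and $D(x)$ denotes the number of divisors of a nonzero integer $x$. Thus $D(x)\ge4$ if $|x|>1$, and $D(x)\ge8$ if $x$ is even and $|x|>4$. Euler's function is denoted by $\varphi$.

Fix $q\ne0$ and write $b=b_q$. For nonzero integers $m,n$ with $1+qmn\ne0$, set
\[
f(m,n)=\frac{m}{1+qmn}.
\]

\begin{lem}\label{l:collision}
If $f(m,n)\equiv f(m',n')\pmod{\bZ}$ for two distinct pairs $(m,n)$ and $(m',n')$, then $q$ is a $2$--step relation number.
\end{lem}

\begin{proof}
The row vector $(1,0)b^ma^n=(1+qmn,qm)$ is proportional to $(1,qf(m,n))$. Also $(1,qu)b^k=(1,q(u+k))$ for all $u$. So if $k=f(m',n')-f(m,n)$, then
\[
b^ma^nb^ka^{-n'}b^{-m'}
\]
preserves the line through $(1,0)$, which means that it is lower triangular. If $k\ne0$, we are done. If $k=0$, then $1/m+qn=1/m'+qn'$. Hence $n\ne n'$, and $b^ma^{n-n'}b^{-m'}$ is the required product.
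\end{proof}

\section{Families of $2$--step relation numbers}\label{s:families}

In this section $s\ge1$ is fixed and $q=s/r$. Let $N,x$ be nonzero integers and let $y$ be a divisor of $x$. Substitution gives
\begin{align}
f(y,x/y)&=ry/N&&\text{if }N=r+sx,\label{e:A}\\
f(ry,x/y)&=y/N&&\text{if }rN=1+sx.\label{e:B}
\end{align}
Lemma~\ref{l:collision} now has the following immediate consequence.

\begin{lem}\label{l:div}
Let $N,x$ be nonzero integers with $N=r+sx$ or $rN=1+sx$. If two distinct divisors of $x$ are congruent modulo $N$, then $s/r$ is a $2$--step relation number.
\end{lem}

\subsection{Density}

\begin{proof}[Proof of Theorem~\ref{t:two}(2)]
For $r>s$, write $N=r+sx$ with $1\le N\le s$. Lemma~\ref{l:div} applies whenever $D(x)>s$. So it is enough to recall why the integers with at most $s$ divisors have density zero. Given $\epsilon>0$, the divergence of $\sum 1/p$ over the primes provides $s$ disjoint finite sets of primes, each satisfying $\prod(1-1/p)<\epsilon/s$. Outside a set of density less than $\epsilon$, an integer has a prime factor in each of these sets, and so has more than $s$ divisors.
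\end{proof}

\subsection{Prime denominators and residue classes}

Since $b_q=b_{q/k}^k$, the set of $2$--step relation numbers is closed under division by nonzero integers. In particular, the sign of $r$ is immaterial.

\begin{lem}\label{l:prime}
If $s/p$ is a $2$--step relation number for all large primes $p$, then so is $s/r$ for all but finitely many nonzero integers $r$.
\end{lem}

\begin{proof}
The conclusion holds for every $r$ with a large prime factor. It also holds if $D(r)>s$. Indeed, $r$ then has distinct divisors $d\equiv d'\pmod s$. Choose positive integers $n,n'$ with $d+sn=d'+sn'\ne0$. Then
\[
f(r/d,n)=\frac{r}{d+sn}=f(r/d',n'),
\]
and Lemma~\ref{l:collision} applies. Only finitely many integers have bounded prime factors and at most $s$ divisors.
\end{proof}

\begin{defn}
A pair of integers $(N,M)$ with $N\ne0$ and $M\ge1$ is \emph{admissible} if $N$ divides $1+sMz$ for some divisor $z$ of $M$.
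\end{defn}

\begin{lem}[{cf.~\cite[Lemma 3.2]{KK}}]\label{l:adm}
Let $s\ge2$ and let $(N,M)$ be admissible. Then $s/r$ is a $2$--step relation number for all but finitely many $r$ satisfying $r\equiv N$ or $rN\equiv1\pmod{sM}$.
\end{lem}

\begin{proof}
Write $NN'=1+sMz$ with $z\mid M$, and note that $N'\ne0$. The pair $(N',M)$ is admissible too, and $rN\equiv1$ is equivalent to $r\equiv N'\pmod{sM}$. So we may assume that $r=N+sMu$, with $u\ne0$ and $|r|>1$. Then
\[
rN'=1+sx,\qquad\text{where }x=M(z+uN')\ne0.
\]
The divisors $z$ and $z+uN'$ of $x$ are distinct and congruent modulo $N'$, so Lemma~\ref{l:div} applies.
\end{proof}

\section{Fixed numerators}

We prove Theorem~\ref{t:two}(1). For $s=1$, apply Lemma~\ref{l:div} with $N=1$ and the divisors $\pm1$. Now let $2\le s\le27$. By Lemma~\ref{l:prime}, we may assume that $|r|$ is a sufficiently large prime.

Let $N\le N'$ be the integers in $[1,s/2]$ that represent $\pm r$ and $\pm r^{-1}$ modulo $s$, in some order. Thus $NN'\equiv\pm1\pmod s$. After changing the sign of $r$ if necessary, we can pick an integer $\rho$ such that
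\[
\rho\equiv N\pmod s,\qquad \rho\equiv r\ \text{ or }\ \rho\equiv r^{-1}\pmod{60s}.
\]
In particular, $\rho$ is coprime to $30$. By Lemma~\ref{l:adm}, we are done if $\rho\equiv L\pmod{sM}$ for some $(L,M)$ in a fixed finite list of admissible pairs with $M\mid60$.

\medskip
\noindent\underline{Case 1: $N\in\{1,2,3,4,6\}$.}
Here $s\equiv\pm1\pmod N$, so $(N,1)$ is admissible.

\medskip
\noindent\underline{Case 2: $N\in\{5,7,9\}$ and $s$ is odd.}
Every unit modulo $N$, and in particular $-s^{-1}$, is one of $\pm1,\pm2,\pm4$. So $(N,1)$ or $(N,2)$ is admissible. Since $\rho$, $N$ and $s$ are odd, we have $\rho\equiv N\pmod{2s}$.

\medskip
\noindent\underline{Case 3: $N=N'$.}
We argue directly. Choose the sign of $r$ so that $r\equiv N\pmod s$, and write
\[
N=r+sx,\qquad \pm rN=1+sx'.
\]
Formulas~\eqref{e:A} and~\eqref{e:B} evaluate $f$ at $D(x)+D(x')$ pairs $(m,n)$. These pairs are distinct, because $mn=x$ in the first family, $mn=rx'$ in the second, and $r\nmid x$. As $r$, $x$ and $x'$ are coprime to $N$, all the values are reduced fractions with denominator $N$. By Lemma~\ref{l:collision}, it suffices to show that
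\[
D(x)+D(x')>\varphi(N).
\]
The left side is at least $8$, and $\varphi(N)\le6$ unless $N\in\{11,13\}$. For those two values, the conditions $2N\le s\le27$ and $N^2\equiv\pm1\pmod s$ leave only $N=11$ and $s=24$. Then $x=(11-r)/24$ and $x'=(11r-1)/24$, so that $11x+x'=5$. One of $x,x'$ is therefore even, and $D(x)+D(x')\ge12>\varphi(11)$.

\medskip
\noindent\underline{Case 4: all remaining classes.}
If neither Case 1 nor Case 3 applies, then $5\le N<N'\le13$ and $N\ne6$. Since $s$ divides $NN'\pm1$ and $2N'\le s\le27$, the triple $(s,N,N')$ is one of
\begin{gather*}
(17,5,7),\ (19,7,8),\ (23,5,9),\ (23,7,10),\ (25,9,11),\ (27,5,11),\\
(18,5,7),\ (22,5,9),\ (26,7,11),\ (27,8,10).
\end{gather*}
The first six fall under Case 2. For the last four, write $\rho=N+su$. Each row of Table~\ref{tab} exhibits an admissible pair $(N+sj,M)$, and so settles the class $u\equiv j\pmod M$.

\begin{table}[ht]
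\[
\begin{array}{c|rr|rrl}
(s,N)&j&M&N+sj&z&|1+sMz|\\ \hline
(18,5)&0&2&5&-1&35=5\cdot7\\
&0&3&5&1&55=5\cdot11\\
&1&3&23&-3&161=23\cdot7\\
&-1&6&-13&3&325=13\cdot25\\ \hline
(22,5)&0&2&5&1&45=5\cdot9\\
&0&3&5&-1&65=5\cdot13\\
&1&4&27&-4&351=27\cdot13\\
&-1&12&-17&-2&527=17\cdot31\\ \hline
(26,7)&0&2&7&2&105=7\cdot15\\
&0&3&7&-1&77=7\cdot11\\
&-1&4&-19&2&209=19\cdot11\\
&0&5&7&5&651=7\cdot93\\
&2&5&59&-5&649=59\cdot11\\
&1&20&33&-4&2079=33\cdot63\\
&-1&30&-19&-1&779=19\cdot41\\ \hline
(27,8)&0&3&8&-1&80=8\cdot10\\
&-1&6&-19&-2&323=19\cdot17\\
&0&5&8&1&136=8\cdot17\\
&-1&10&-19&-5&1349=19\cdot71\\
&-3&10&-73&10&2701=73\cdot37\\
&-2&15&-46&-5&2024=46\cdot44
\end{array}
\]
\caption{Admissible pairs for Case 4.}\label{tab}
\end{table}

It remains to see that $u$ always lies in one of the listed classes. Recall that $\rho$ is coprime to $30$.
\begin{itemize}
\item Let $s=18$. If $u$ avoids the first three classes, then $u\equiv-1\pmod6$.
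\item Let $s=22$, so that $u\not\equiv1\pmod3$. If $u$ avoids the first three classes, then $u\equiv-1\pmod{12}$.
\item Let $s=26$, so that $u\not\equiv1\pmod3$ and $u\not\equiv3\pmod5$. If $u$ avoids the first three classes, then $u\equiv5\pmod{12}$. The last four rows cover $u\equiv0,2,1,4\pmod5$, respectively.
\item Let $s=27$, so that $u$ is odd and $u\not\equiv1\pmod5$. If $u$ avoids the first two classes, then $u\equiv1\pmod6$. The last four rows cover $u\equiv0,4,2,3\pmod5$, respectively.
\end{itemize}
This proves Theorem~\ref{t:two}(1).\qed

\section{General rational parameters}

We prove Theorem~\ref{t:all}. As $G_0$ is cyclic and $G_{-q}=G_q$, we may take $q=s/r\in(0,4)$ with $r\ge1$. \emph{Throughout this section we assume, for a contradiction, that $G_q$ is free of rank two.} Any two generators of such a group form a basis, so $a$ and $b=b_q$ do.

Let $\|\cdot\|$ be the Euclidean operator norm. For $g\in G_q$, let $\lambda(g)$ be the least integer $d\ge0$ such that $r^dg$ has integer entries. Then
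\[
\lambda(gh)\le\lambda(g)+\lambda(h),\qquad\lambda(g^{-1})=\lambda(g).
\]
All constants below depend only on $q$.

\subsection{Three preliminary lemmas}

\begin{lem}\label{l:free}
Put $A=a^{3r}$ and $B=b^{3r}$, which lie in $\SL_2(\bZ)$. There are elements $t_0,t_1,\ldots$ of $G_q$ and a constant $\kappa\ge2$ such that:
\begin{enumerate}
\item $A,B,t_0,t_1,\ldots$ freely generate a subgroup of $G_q$;
\item $\|t_j\|\le\kappa$ and $\|t_0^j\|\le\kappa$ for all $j\ge0$;
\item $\lambda(t_j)\le2j+1$ for all $j\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $e=ab^{-1}$ and $e_i=a^iea^{-i}$, and define
\[
t_j=e_1^{\,j}\,e_0\,e_1^{-j}.
\]
The trace of $e$ is $2-q\in(-2,2)$. Hence $e_0$ and $e_1$ are conjugate to rotations, and their powers are bounded. This gives (2), and (3) follows from $\lambda(e_i)\le1$.

Let $m=3r$. The group $G_q$ is free on $a,e$. The kernel of the map $G_q\to\bZ/m\bZ$ with $a\mapsto1$ and $e\mapsto0$ has the Schreier basis $A,e_0,\ldots,e_{m-1}$. Since
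\[
B=(e^{-1}a)^m=e_0^{-1}e_1^{-1}\cdots e_{m-1}^{-1}A,
\]
we may replace $e_{m-1}$ by $B$ in this basis. As $m\ge3$, the elements $A,B,e_0,e_1$ are thus part of a free basis. The conjugates $t_j$ of $e_0$ freely generate a subgroup of $\langle e_0,e_1\rangle$, and (1) follows.
\end{proof}

\begin{lem}[cf.~\cite{Beardon}]\label{l:growth}
There are constants $\sigma>1$ and $c>0$ such that, for every $R\ge1$, the group $\langle A,B\rangle$ has at least $cR^\sigma$ elements of norm at most $R$.
\end{lem}

\begin{proof}
Since $A$ is unipotent, there is $C\ge2$ with $\|A^kB\|\le Ck$ for all $k\ge1$. The harmonic series diverges, so we can choose first $K$ and then $\sigma>1$ with
\[
\sum_{k=1}^K(Ck)^{-\sigma}\ge1.
\]
Let $\nu(R)$ count the finite sequences $(k_1,\ldots,k_l)$ of integers in $[1,K]$, including the empty one, for which $\prod_i(Ck_i)\le R$. The corresponding elements $A^{k_1}B\cdots A^{k_l}B$ are distinct and have norm at most $R$.

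We claim that $\nu(R)\ge cR^\sigma$ with $c=(CK)^{-\sigma}$. For $1\le R\le CK$, this holds because $\nu(R)\ge1$. For $R>CK$, induction on $\lfloor\log_2R\rfloor$ gives
\[
\nu(R)\ge\sum_{k=1}^K\nu\Big(\frac R{Ck}\Big)\ge cR^\sigma\sum_{k=1}^K(Ck)^{-\sigma}\ge cR^\sigma.\qedhere
\]
\end{proof}

\begin{lem}\label{l:pairs}
There is a constant $c_0>0$ with the following property. If $(g_x)_{x\in X}$ is a finite family in $\SL_2(\bR)$ with all norms at most $T$, where $T\ge1$, then at least $c_0|X|^2/T^2$ ordered pairs $(x,x')$ satisfy $\|g_x^{-1}g_{x'}\|\le2$.
\end{lem}

\begin{proof}
In the upper half-plane, the hyperbolic distance between $g(i)$ and $g'(i)$ is $2\log\|g^{-1}g'\|$. So the points $g_x(i)$ lie in the disc of radius $2\log T$ about $i$. A hyperbolic disc of radius $\ell$ has area at most $\pi\exp(\ell)$. Hence a maximal $(\log2)$--separated subset of our disc has $O(T^2)$ points, and the closed discs of radius $\log2$ about these points cover it. This partitions $X$ into $O(T^2)$ classes, within each of which $\|g_x^{-1}g_{x'}\|\le2$. The Cauchy--Schwarz inequality, applied to the sizes of the classes, finishes the proof.
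\end{proof}

\subsection{The counting argument}

For $j\ge1$, let $H_j=\langle A,B,t_0,\ldots,t_{j-1}\rangle$. By Lemma~\ref{l:free},
\[
H_{j+1}=H_j*\langle t_j\rangle.
\]

\begin{defn}
Let $j\ge1$ and $d\ge2j+3$ be integers. A \emph{$(j,d)$--set} is a finite set $S\subseteq H_j$ such that $\|h\|\le\kappa$ and $\lambda(ht_j)\le d$ for all $h\in S$.
\end{defn}

For such a set, the matrices $r^dht_j$ are distinct and have integer entries of absolute value at most $\kappa^2r^d$. So $|S|\le(3\kappa^2r^d)^4$, and
\begin{equation}\label{e:upper}
\frac{\log|S|}{d}\le4\log(3\kappa^2r).
\end{equation}
We now show that the left side can always be increased by a definite factor. Fix an integer $n>4/(\sigma-1)$.

\begin{lem}\label{l:amplify}
There is an integer $N_0\ge2$, independent of $j$ and $d$, with the following property. If $S$ is a $(j,d)$--set with $|S|\ge N_0$, then for some integer $p\in[3,2n+1]$ there is a $(j+1,pd)$--set $S'$ with $|S'|\ge|S|^{p+1}$.
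\end{lem}

\begin{proof}
Write $N=|S|$ and $t=t_j$, and set
\[
R=N^{2/(\sigma-1)},\qquad\Gamma=\{\gamma\in\langle A,B\rangle:\|\gamma\|\le R\}.
\]
The set $\Gamma$ consists of integer matrices, so it is finite. By Lemma~\ref{l:growth},
\begin{equation}\label{e:gain}
|\Gamma|^2/R^2\ge c^2R^{2\sigma-2}=c^2N^4.
\end{equation}
To each $x=(h_1,\ldots,h_n,\gamma)\in S^n\times\Gamma$, associate
\[
g_x=h_1t\,h_2t\cdots h_nt\,\gamma,
\]
which has norm at most $\kappa^{2n}R$. Call a pair $(x,x')$ \emph{close} if $\|g_x^{-1}g_{x'}\|\le2$. By Lemma~\ref{l:pairs}, there are at least $c_1N^{2n}|\Gamma|^2/R^2$ close pairs, where $c_1=c_0\kappa^{-4n}$.

Only $N^n|\Gamma|^2$ pairs have $h_i=h_i'$ for all $i$. By the choice of $n$, we have $R^2/N^n\to0$ as $N\to\infty$. So if $N_0$ is large, these account for at most half of the close pairs. Sort the other close pairs by the first index $k$ with $h_k\ne h_k'$. By~\eqref{e:gain}, some $k\in[1,n]$ occurs for at least $c_2N^{2n+4}$ of them, where $c_2=c_1c^2/(2n)$. Fix this $k$, and let $S'\subseteq H_{j+1}$ be the set of the corresponding elements
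\begin{equation}\label{e:word}
g_x^{-1}g_{x'}
=\gamma^{-1}(t^{-1}h_n^{-1})\cdots(t^{-1}h_{k+1}^{-1})\;
t^{-1}(h_k^{-1}h_k')\,t\;(h_{k+1}'t)\cdots(h_n't)\,\gamma'.
\end{equation}

Put $p=2(n-k+1)+1$. Each $g\in S'$ has norm at most $2\le\kappa$. Apart from the integer matrices $\gamma^{-1}$ and $\gamma'$, it is a product of $p-1$ factors of the form $(ht)^{\pm1}$ with $h\in S$. Hence
\[
\lambda(gt_{j+1})\le(p-1)d+2j+3\le pd.
\]
Also $pd\ge3d\ge2(j+1)+3$. So $S'$ is a $(j+1,pd)$--set.

It remains to count $S'$. An element of the free product $H_j*\langle t\rangle$ has a unique expression $u_0t^{\epsilon_1}u_1\cdots t^{\epsilon_l}u_l$ in which $u_i\in H_j$, $\epsilon_i=\pm1$, and $u_i\ne1$ whenever $\epsilon_{i+1}=-\epsilon_i$. The expression~\eqref{e:word} is of this kind, because $h_k^{-1}h_k'\ne1$. So the element $g_x^{-1}g_{x'}$ determines $\gamma$, $\gamma'$, the product $h_k^{-1}h_k'$, and all $h_i,h_i'$ with $i>k$. Together with $h_1,\ldots,h_k$, it determines the pair $(x,x')$. Each element of $S'$ therefore comes from at most $N^k$ of our pairs. If $N_0\ge1/c_2$, we obtain
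\[
|S'|\ge c_2N^{2n+4-k}\ge N^{2n+3-k}\ge N^{2n+4-2k}=N^{p+1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:all}]
By Lemma~\ref{l:free}, the set $S_1=\{t_0,t_0^2,\ldots,t_0^{N_0}\}$ has $N_0$ elements and is a $(1,d_1)$--set for $d_1=N_0+3$. Applying Lemma~\ref{l:amplify} repeatedly, we obtain $(j,d_j)$--sets $S_j$ with $|S_j|\ge N_0$ and
\[
\frac{\log|S_{j+1}|}{d_{j+1}}\ge\Big(1+\frac1{2n+1}\Big)\frac{\log|S_j|}{d_j}
\]
for all $j\ge1$. Since $\log|S_1|>0$, these ratios tend to infinity, contradicting~\eqref{e:upper}. So $G_q$ is not free of rank two.
\end{proof}

Together with Theorem~\ref{t:two}, this completes the proof of Theorem~\ref{t:KK}.

\begin{thebibliography}{99}

\bibitem{Beardon}
A.~F. Beardon, \emph{The exponent of convergence of Poincar\'e series}, Proc. London Math. Soc. (3) \textbf{18} (1968), 461--483.

\bibitem{Brenner}
J.~L. Brenner, \emph{Quelques groupes libres de matrices}, C. R. Acad. Sci. Paris \textbf{241} (1955), 1689--1691.

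\bibitem{BFMvL}
N.~Brody, D.~Fisher, M.~Mj and W.~van Limbeek, \emph{Greenberg--Shalom's commensurator hypothesis and applications}, arXiv:2308.07785.

\bibitem{BTWZZ}
C.~Buyalos, J.~Thadani, X.~Wang, B.~Zykoski and M.~Zshornack, \emph{A family of accumulation points of non-free rational numbers}, arXiv:2511.10422.

\bibitem{ET}
C.~Elsholtz and T.~Tao, \emph{Counting the number of solutions to the Erd\H{o}s--Straus equation on unit fractions}, arXiv:1107.1010.

\bibitem{Farbman}
S.~P. Farbman, \emph{Non-free two-generator subgroups of $\SL_2(\mathbb{Q})$}, Publ. Mat. \textbf{39} (1995), 379--391.

\bibitem{JY}
W.~Jang and D.~Yi, \emph{On non-freeness of groups generated by two parabolic matrices with rational parameters: limit points and the orbit test}, arXiv:2512.20524.

\bibitem{KK}
S.~Kim and T.~Koberda, \emph{Non-freeness of groups generated by two parabolic elements with small rational parameters}, Michigan Math. J. \textbf{71} (2022); arXiv:1901.06375.

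\bibitem{LU}
R.~C. Lyndon and J.~L. Ullman, \emph{Groups generated by two parabolic linear fractional transformations}, Canad. J. Math. \textbf{21} (1969), 1388--1403.

\bibitem{MY}
C.~G. Moreira and J.-C. Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. (2) \textbf{154} (2001), 45--96.

\bibitem{NB}
C.-F. Nyberg-Brodda, \emph{On congruence subgroups of $\SL_2(\bZ[\frac1p])$ generated by two parabolic elements}, arXiv:2312.11258.

\bibitem{Sanov}
I.~N. Sanov, \emph{A property of a representation of a free group}, Dokl. Akad. Nauk SSSR \textbf{57} (1947), 657--659.

\bibitem{Smilga}
I.~Smilga, \emph{New sequences of non-free rational points}, C. R. Math. Acad. Sci. Paris \textbf{359} (2021), 983--989.

\bibitem{SW}
B.~M. Stewart and W.~A. Webb, \emph{Sums of fractions with bounded numerators}, Canad. J. Math. \textbf{18} (1966), 999--1003.

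\bibitem{Yaari}
R.~Yaari, \emph{Long relators in groups generated by two parabolic elements}, Groups Geom. Dyn. (2025), doi:10.4171/GGD/899.

\end{thebibliography}

\end{document}
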